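\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}\newcommand{\G}{\mathbf G}\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rank}}\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Hom}{\operatorname{Hom}}
\begin{document}
\title[Counting the small linear forms in logarithms]{Linear forms in logarithms:\\
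an effective count of the exceptions, of the best possible order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J86; Secondary 11J82, 11J87}

\begin{abstract}
Let $a_1,\dots,a_n$ be multiplicatively independent positive rational numbers with numerators and
denominators at most $A$. We prove that
\[
|b_0+b_1\log a_1+\dots+b_n\log a_n|\ \ge\ \frac1{(n+1)!}\,\max(2,|b_0|,\dots,|b_n|)^{-n-\eps}
\]
for all integer vectors outside at most $c(n,\eps)\log\log A$ hyperplanes. The constant $c(n,\eps)$ is
effective and polynomial in $n$ and $1/\eps$, and the order $\log\log A$ cannot be lowered. The heights of the
exceptions lie in an effectively bounded number of intervals. This is a uniform and quantitative form
of the ineffective measure of G.~V.~Chudnovsky. It follows from one inequality, valid over every number
field, which says that a bound of Baker's type holds for the \emph{product} of the suitably normalized
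exponents of any number of small forms of separated heights. As an application, the
denominators of the convergents of $\pi$ and of $\log2$ satisfy $\log\log q_k\ll(k\log k)^{2/3}$.
\end{abstract}
\maketitle

\noindent\textit{Contribution and source attribution.}
The result improved here is Theorem~1.1 of \cite{C}. The underlying method is due to OpenAI \cite{OAI}.
It attaches one additive variable to each approximation, gives these variables separated weights, and works at
the multiples of one point. It was adapted to logarithms of rational numbers in \cite{LJZ,L} and to $n$ logarithms
in \cite{C}. Section~\ref{sec:new} describes the new steps and Section~\ref{sec:used} the borrowed
ones. No theorem of these four papers is assumed. Unlike those of \cite{C}, the proofs below have not been
checked by a computer.

\section{Results}

\subsection{The theorems}
For $b=(b_0,\dots,b_n)\in\Z^{n+1}$ let $H(b)=\max(2,|b_0|,\dots,|b_n|)$. The numbers $C_1,C_2,C_3$ and the
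constants implied by $\ll$ are effectively computable, and they are absolute unless a dependence is shown.

\begin{theorem}\label{main}
Let $n\ge1$, $0<\eps\le1$ and $A\ge16$. Let $a_1,\dots,a_n$ be multiplicatively independent positive
rational numbers with numerators and denominators at most $A$. Then
\begin{equation}\label{eq:main}
|b_0+b_1\log a_1+\dots+b_n\log a_n|\ \ge\ \frac{H(b)^{-n-\eps}}{(n+1)!}
\end{equation}
for all $b\in\Z^{n+1}$ outside a union of at most
\[
C_1\,n^4\eps^{-3}\log(2n/\eps)\,\big(\log\log A+n\log(2n/\eps)\big)
\]
proper subspaces of $\Q^{n+1}$. Conversely, for every $A$ that is large in terms of $n$ there are such
$a_1,\dots,a_n$ for which at least $\log\log A/(n\log(n+5))-O_n(1)$ subspaces are needed, for every
$\eps\in(0,1]$.
\end{theorem}

We work in the following generality. Let $\K\subset\C$ be a number field of degree $D$. Put $d=D$ if
$\K\subset\R$ and $d=D/2$ otherwise. Let $\lambda_1,\dots,\lambda_n\in\C$ be linearly independent over $\Q$, with
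$\alpha_j=e^{\lambda_j}\in\K$. Writing $\mathrm h$ for the absolute logarithmic Weil height, choose
\[
s_j\ge\max\big(1,\mathrm h(\alpha_j),|\lambda_j|\big),\qquad\text{and put}\qquad\Omega=s_1\cdots s_n .
\]
For $b\in\mathcal O_\K^{n+1}$ let $\Lambda(b)=b_0+b_1\lambda_1+\dots+b_n\lambda_n$, and let $H(b)$ be the maximum of $2$
and of the absolute values of all conjugates of the $b_j$.

\begin{definition}
Let $\kappa\ge n$. A real number $Q\ge2$ is \emph{$\kappa$-exceptional} if there is a nonzero
$b\in\mathcal O_\K^{n+1}$ with
\[
H(b)\le Q\qquad\text{and}\qquad|\Lambda(b)|\le Q^{1-d(\kappa+1)} .
\]
\end{definition}

For $\K=\Q$ and for imaginary quadratic fields the last condition is $|\Lambda(b)|\le Q^{-\kappa}$. For every $\K$,
the box principle gives solutions with $\kappa=n$ for all $Q$, up to a constant factor.

\begin{theorem}\label{thm:int}
Let $0<\eps\le1$, $R=600n^3\eps^{-2}$ and $M=\log\Omega+n^2\log(2nD/\eps)$.
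\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item The $(n+\eps)$-exceptional numbers lie in a union of at most $C_2\,n^2\eps^{-2}M$ intervals of the form
$[Q,Q^R]$ with $Q\ge2$.
\item The vectors $b\in\mathcal O_\K^{n+1}$ with
\begin{equation}\label{eq:sub}
|\Lambda(b)|<\big((n+1)!\big)^{-d}H(b)^{1-d(n+1+\eps)}
\end{equation}
lie in at most $C_3\,n^3\eps^{-3}\log(2n/\eps)\,M$ proper subspaces of $\K^{n+1}$.
\end{enumerate}
\end{theorem}

By (a) the exceptional numbers form a bounded set. Hence $\Lambda(b)\ne0$ for $b\ne0$, and
$|\Lambda(b)|>H(b)^{1-d(n+1+\eps)}$ for all but finitely many $b$. For $\K=\Q$ this is the main theorem of \cite{C}.

Both theorems come from the next one. For $\kappa\ge n$ put
\[
\Phi(\kappa)=\Big(\frac{\kappa+1}{n+1}\Big)^{n+1}\Big(\frac n\kappa\Big)^{n}.
\]
This function increases from $\Phi(n)=1$, and it grows linearly as $\kappa\to\infty$.

\begin{theorem}[Product inequality]\label{thm:prod}
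Let $m\ge1$, $0<\sigma\le1$ and $P=1000\,n^2D\,(m+\log\Omega)/\sigma$. For $1\le i\le m$ let $\kappa_i\ge n$ and let
$Q_i$ be $\kappa_i$-exceptional. Suppose that
\begin{equation}\label{eq:sep}
\log Q_1\ge P^4,\qquad\log Q_{i+1}\ge\frac{12\,\kappa_i}{\sigma}\,\log Q_i\quad(1\le i<m).
\end{equation}
Then
\[
\Phi(\kappa_1)\cdots\Phi(\kappa_m)\ \le\ e^{\sigma m}\,P^{20n^2}\,\Omega .
\]
\end{theorem}

\begin{corollary}\label{cor:cf}
Let $\theta=\pi$, or $\theta=\log a$ with a positive rational $a\ne1$. For $0<\eps\le1$ the number of reduced fractions
$p/q$ with $|q\theta-p|<\frac12\max(2,|p|,q)^{-1-\eps}$ is $\ll_\theta\eps^{-3}\log^2(2/\eps)$. The denominators of the
convergents of $\theta$ satisfy
\[
\log\log q_k\ll_\theta(k\log k)^{2/3}\qquad(k\ge2).
\]
\end{corollary}

\subsection{Context}
Baker's theory \cite{Ba,BW,Wa} bounds the exponent of a single form effectively, by a multiple of $\Omega$. It says
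nothing about forms whose exponent lies between $n$ and that bound. The optimal exponent was reached in 2026,
first for $\pi$ \cite{OAI}, then for one logarithm of a rational number \cite{LJZ,L}, then for $n$ of them \cite{C}.
D.~V. and G.~V.~Chudnovsky \cite{CC} treat homogeneous forms with rational coefficients in logarithms of positive
algebraic numbers, and Yu \cite{Yu} proves an analogue of Ridout's theorem for $\pi$. These results are ineffective, and
to our knowledge no bound for the number of exceptions has appeared. For continued fractions, the exponent $2$
by itself gives only $\log\log q_k=o(k)$.

For algebraic numbers, the exceptions to Roth's theorem were counted by Davenport and Roth \cite{DR} and by Bombieri
and van der Poorten \cite{BP}. Schmidt \cite{Sc} counted the exceptional subspaces in the Subspace Theorem, and
interval results like Theorem~\ref{thm:int}(a) are in \cite{EF}. In Roth's theorem for a number of degree $D$,
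Evertse \cite[Theorem~1.1]{Ev} bounds the number of large solutions by
$2^{25}\eps^{-3}\log(2D)\log(\eps^{-1}\log2D)$. In our results the part of the degree is played by $\Omega$.
Corollary~\ref{cor:cf} is the counterpart of the bound $\log\log q_k\ll k^{2/3+\eps}$ of Adamczewski and
Bugeaud \cite{AB} for algebraic numbers.

\subsection{Structure of the proof}
Section~\ref{sec:red} derives all the other statements from Theorem~\ref{thm:prod}, and constructs the examples for
Theorem~\ref{main}. The proof of Theorem~\ref{thm:prod} has a geometric half and an arithmetic half.

The geometric half is a zero estimate on the product of a torus and an affine space. It is stated in
Section~\ref{sec:zero} and proved in Sections~\ref{sec:curve} and~\ref{sec:nef}.

In the arithmetic half, Sections~\ref{sec:ar} and~\ref{sec:an}, we construct a polynomial that vanishes to high order
at the identity. The small forms force it to vanish to high order at many multiples of a point.
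Section~\ref{sec:par} chooses the parameters so that this contradicts the zero estimate.

\subsection{What is new relative to \texorpdfstring{\cite{C}}{[C]}}\label{sec:new}
\begin{enumerate}[leftmargin=2em]
\item \emph{A separation that does not grow with $m$.} The weights in \cite{C} are separated by a constant larger than
$m^m$, which comes from a multiplicity estimate. Since $m$ has to be of order $\log\log A$, any unbounded function of
$m$ would spoil Theorem~\ref{main}. We bound the order of a polynomial along a curve directly
(Lemma~\ref{lem:along}), and obtain the ratio in \eqref{eq:sep}.
\item \emph{No general position and no induction on $n$.} In \cite{C} the forms are put in general position by
means of the ineffective theorem for $n-1$ logarithms. Here the forms are arbitrary, and we choose an extremal
lattice of characters (Section~\ref{sec:lattice}).
\item \emph{Unequal exponents.} Each form receives three weights, adapted to its own exponent. This
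produces the function $\Phi$ and the first power of $\Omega$. Siegel's lemma and a zero estimate replace the
determinant and the interpolation theorem.
\end{enumerate}

\subsection{Conventions}
A sublattice is \emph{primitive} if the quotient is torsion-free. Volumes in the real span of a lattice are
normalized so that the lattice has covolume $1$. For a multi-index $\beta$ we write $|\beta|=\sum\beta_i$ and
$w\cdot\beta=\sum w_i\beta_i$. Taking the norm shows that a nonzero $x\in\mathcal O_\K$ with all conjugates at most
$B$ in absolute value satisfies
\begin{equation}\label{eq:liou}
|x|\ge B^{1-d}.
\end{equation}

\section{Reduction and selection}\label{sec:red}

In this section we assume Theorem~\ref{thm:prod}.

\subsection{Proof of Theorem \ref{thm:int}(a)}
The derivative of $\log\Phi$ is $(\kappa-n)/(\kappa(\kappa+1))$. Hence
\[
\log\Phi(n+\eps)\ge\frac{\eps^2}{2(n+1)(n+2)}\ge2\sigma,\qquad\text{where }\sigma=\frac{\eps^2}{24n^2}.
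\]
Put $m=\lceil cM/\sigma\rceil$ with $c\ge1$. Then $P\ll c\,n^6D\eps^{-4}M$. Since $n^2\log M\le M+n^2\log n^2$, we get
$n^2\log P\ll(1+\log c)M$. So we can fix an absolute $c$ for which $\sigma m>20n^2\log P+\log\Omega$, and then
$\Phi(n+\eps)^m>e^{\sigma m}P^{20n^2}\Omega$. Also $12(n+\eps)/\sigma\le R$.

The set of $(n+\eps)$-exceptional numbers is closed. Let $Q_1$ be its least element that is at least $\exp(P^4)$, and
let $Q_{i+1}$ be its least element that is at least $Q_i^R$, as long as such elements exist. By Theorem~\ref{thm:prod}
the sequence has fewer than $m$ terms. The set is therefore covered by the intervals $[Q_i,Q_i^R]$ and by
$[2,\exp(P^4)]$. The last interval is covered by $O(\log P)=O(M)$ intervals of the required form. \qed

\subsection{Proof of Theorem \ref{thm:int}(b)}
Let $Q\ge2$ and $Q'=Q^{1+\eps/(n+1)}$. Take $n+1$ solutions of \eqref{eq:sub} with heights in $[Q,Q']$, and let
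$x\in\mathcal O_\K$ be their determinant. Its conjugates are at most $(n+1)!\,Q'^{\,n+1}$. Replacing the column of the
$b_0$ by the column of the $\Lambda(b)$ gives
\[
|x|<\big((n+1)!\big)^{1-d}Q'^{\,n}Q^{1-d(n+1+\eps)}\le\big((n+1)!\,Q'^{\,n+1}\big)^{1-d}.
\]
So $x=0$ by \eqref{eq:liou}, and the solutions with heights in $[Q,Q']$ lie in one proper subspace.

The height of a nonzero solution of \eqref{eq:sub} is $(n+\eps)$-exceptional, and each interval in (a) is covered by
$O(n\eps^{-1}\log R)$ intervals $[Q,Q']$. This proves (b). \qed

\subsection{Proof of Theorem \ref{main}}
The upper bound is Theorem~\ref{thm:int}(b) with $\K=\Q$ and $s_j=\log A$.

For the converse, let $X_0$ be an integer that is large in terms of $n$, and put $X_r=X_{r-1}^{n+5}$. Starting
from $\xi^{(0)}=0$, we construct $\xi^{(r)}\in\R^n$ and $b^{(r)}\in\Z^{n+1}$ for $r\ge1$ such that:
\begin{itemize}[leftmargin=2em]
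\item the cubes $B_r=\{\xi:\max_j|\xi_j-\xi^{(r)}_j|\le X_r^{-n-3}\}$ are nested;
\item $H(b^{(r)})\le2X_r$, and the form $b^{(r)}_0+\sum_jb^{(r)}_j\xi_j$ vanishes at $\xi^{(r)}$;
\item any $n+1$ or fewer of the vectors $b^{(r)}$ are linearly independent.
\end{itemize}
At step $r$, the subspaces spanned by at most $n$ earlier vectors lie in at most $r^n$ hyperplanes. A product of
$r^n$ nonzero linear forms cannot vanish on the whole grid
\[
\big(-\lfloor X_r\xi^{(r-1)}_1\rfloor,\,X_r,\,0,\dots,0\big)+\{0,\dots,r^n\}^{n+1},
\]
so we can take $b^{(r)}$ in the grid and off these hyperplanes. Its form has absolute value at most $(n+2)r^n$ at
$\xi^{(r-1)}$. Moving the first coordinate by at most $(n+2)r^n/X_r$ gives a zero $\xi^{(r)}$. Since
$(n+3)r^n\le X_{r-1}^2$, we have $B_r\subset B_{r-1}$. On $B_r$ the form has absolute value at most
\[
2nX_r^{-n-2}<H(b^{(r)})^{-n-1}/(n+1)! .
\]

Given $A$, let $r$ be the largest index with $X_{r+1}\le A$, so that $r\ge\log\log A/\log(n+5)-O_n(1)$. Let
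$p_1,\dots,p_n$ be the first $n$ primes, and let $q_j$ be the least power of $p_j$ that is at least $X_r^{n+4}$. Put
$a_j=t_j/q_j$, where $t_j\equiv1\pmod{p_1\cdots p_n}$ is as close as possible to $q_j\exp\xi^{(r)}_j$. Then
$t_j,q_j\le A$ and $(\log a_j)_j\in B_r$. The valuations at the $p_j$ show that the $a_j$ are multiplicatively
independent. All of $b^{(1)},\dots,b^{(r)}$ violate \eqref{eq:main}, and a proper subspace contains at most $n$ of
them. \qed

\subsection{Proof of Corollary \ref{cor:cf}}
For $\log a$ take $\K=\Q$ and $b=(-p,q)$. For $\pi$ take $\K=\Q(\sqrt{-1})$, $\lambda_1=\sqrt{-1}\,\pi$ and
$b=(-\sqrt{-1}\,p,q)$. In both cases $n=d=1$, and distinct fractions span distinct lines. So the first assertion
is Theorem~\ref{thm:int}(b).

Put $c=|\theta|+2$. Since $|q_j\theta-p_j|<1/q_{j+1}$, every $Q$ with $cq_j\le Q\le q_{j+1}^{1/(1+\eps)}$ is
$(1+\eps)$-exceptional. These intervals are disjoint. Let $l_j\ge0$ be the length of the $j$-th one in the variable
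$\log\log Q$. By Theorem~\ref{thm:int}(a), $\sum_jl_j\ll_\theta\eps^{-2}\log^2(2/\eps)$. For $j\ge2$ we have
$\log q_j\gg j$ and
\[
\log\log q_{j+1}-\log\log q_j\le l_j+\eps+\frac{\log c}{\log q_j}.
\]
Sum over $2\le j<k$ and take $\eps=(k^{-1}\log^2k)^{1/3}$. \qed

\section{The zero estimate}\label{sec:zero}

\subsection{Coordinates}
Let $\Gamma$ be a lattice of rank $k$, $1\le k\le n$, with a norm $\|\cdot\|$ on $\Gamma\otimes\R$. Put
\[
\rho(\Gamma)=k!\,\vol\{\nu\in\Gamma\otimes\R:\|\nu\|\le1\}.
\]
Primitive sublattices carry the restricted norm, and the quotients by them carry the quotient norm.

Let $T$ be the complex torus with the characters $Y^\nu$, $\nu\in\Gamma$. Let $I$ be a finite set of positive integers, and
put $\G=T\times\C^I$ and $g=k+|I|$. A \emph{polynomial} on $\G$ is a linear combination of monomials
$Y^\nu X^\gamma$ with $\nu\in\Gamma$ and $\gamma\in\Z_{\ge0}^I$.

For $i\in I$ let $\ell_i\in\Gamma\otimes\C$ be given, and regard it as a linear form in $z\in\Hom(\Gamma,\C)$. For a primitive
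sublattice $\Gamma'$ put $I(\Gamma')=\{i\in I:\ell_i\in\Gamma'\otimes\C\}$. The formulas
\begin{equation}\label{eq:chart}
Y^\nu=e^{\nu(z)},\qquad X_i=u_i-\ell_i(z)
\end{equation}
define a covering of $\G$ whose deck transformations are translations in $(z,u)$. Choose linear coordinates
$z_1,\dots,z_k$. Then the $z_j$ and $u_i$ give local coordinates centered at any point of $\G$. The derivations
$\partial_{z_j}$, $\partial_{u_i}$ and the differentials $du_i=dX_i+\ell_i(dz)$ are defined on all of $\G$.

\subsection{Weights}
Let $\omega$, $v_0$ and $w_i,v_i$ $(i\in I)$ be positive real numbers. The \emph{degree} of a polynomial is the largest
value of $\omega\|\nu\|+w\cdot\gamma$ on its monomials. The derivations above do not increase it. The \emph{$v$-weight}
of $z^\tau u^\beta$ is $v_0|\tau|+v\cdot\beta$. The \emph{$v$-order} of a polynomial at a point is the least
$v$-weight of a monomial in its Taylor series there. It does not depend on the choice of the $z_j$. The word
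\emph{multiplicity} refers to the ordinary order of vanishing.

As $N\to\infty$, the number of monomials of degree at most $N$ and the number of pairs $(\tau,\beta)$ of $v$-weight less
than $N$ are asymptotic to the corresponding volumes, which are
\begin{equation}\label{eq:count}
\frac{\rho(\Gamma)\,N^g}{g!\,\omega^k\prod_{i\in I}w_i}\qquad\text{and}\qquad\frac{N^g}{g!\,v_0^k\prod_{i\in I}v_i}.
\end{equation}

\begin{theorem}\label{thm:zero}
Let $0<\eta\le\frac14$ and let $x_0,\dots,x_{K-1}$ be distinct points of $\G$. Assume the following.
\begin{enumerate}[label=\textup{(Z\arabic*)},leftmargin=3em]
\item $v_0\le\eta w_i/3$ and $w_i\le v_i$ for $i\in I$, and $v_i\le\eta w_{i'}/3$ for $i<i'$ in $I$.
\item $\omega\|\nu\|\ge12nv_0/\eta$ for all nonzero $\nu\in\Gamma$.
\item If $\Gamma'\subseteq\Gamma$ is primitive and $i\in I(\Gamma')$, then the functions $X_i$ and $Y^\nu$ $(\nu\in\Gamma')$
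together separate the points $x_J$.
\item If $\Gamma'\subsetneq\Gamma$ is primitive and $I(\Gamma')\ne\emptyset$, then
\[
\rho(\Gamma/\Gamma')\Big(\frac{\eta v_0}{12n\omega}\Big)^{k-\rk\Gamma'}\prod_{i\in I\setminus I(\Gamma')}\frac{v_i}{w_i}>1 .
\]
\end{enumerate}
Suppose that, for some $N>0$, a nonzero polynomial $F$ of degree at most $N$ has $v$-order at least $(1-\eta)N$ at every $x_J$. Then
\begin{equation}\label{eq:zero}
K\,(1-2\eta)^g\Big(\frac\omega{v_0}\Big)^k\prod_{i\in I}\frac{w_i}{v_i}\ \le\ \rho(\Gamma).
\end{equation}
\end{theorem}

\section{The curve inequality}\label{sec:curve}

\subsection{The order along a curve}

\begin{lemma}\label{lem:torus}
Suppose that all nonzero elements of $\Gamma$ have norm at least $\delta>0$. Let $f=\sum c_\nu Y^\nu\ne0$ have all its
exponents of norm at most $B$. Then the multiplicity of $f$ at any point of $T$ is at most $4kB/\delta$.
\end{lemma}
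\begin{proof}
A monomial has no zeros, so assume that $f$ has at least two terms. Then $x=2B/\delta\ge1$, and there is a prime $p$ with
$x<p\le2x$. Identify $\Gamma$ with $\Z^k$. The exponents of $f$ are distinct modulo $p$, because their differences have
norm less than $p\delta$. Every function on $\mathbb F_p^k$ is a polynomial of degree at most $k(p-1)$. So the vectors
$(\nu^\tau)_{|\tau|\le k(p-1)}$ attached to the exponents $\nu$ are linearly independent modulo $p$, and hence over
$\C$. Therefore the derivatives $\partial_z^\tau f=\sum c_\nu\nu^\tau Y^\nu$ with $|\tau|\le k(p-1)$ have no common zero.
\end{proof}

\begin{lemma}\label{lem:along}
Assume \textup{(Z1)} and \textup{(Z2)}. Let $F\ne0$ have degree at most $N$, and let $Z\subset\G$ be an irreducible
curve on which no $du_i$ vanishes identically. Then some derivative $\partial_z^\tau\partial_u^\beta F$ with
$v_0|\tau|+v\cdot\beta\le\eta N$ is not identically zero on $Z$.
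\end{lemma}
\begin{proof}
Relabel $I$ as $\{1,\dots,s\}$, keeping its order. Let $r$ be the least multiplicity of $F$ at a point of $Z$; it is
attained on a dense open subset. Choose there a smooth point $x$ of $Z$ with a tangent vector $\mathbf e\ne0$ whose
$u_i$-components are all nonzero. Let $f(z,u)\ne0$ be the homogeneous part of degree $r$ of the Taylor series of $F$
at $x$. It suffices to find a monomial of $f$ of $v$-weight at most $\eta N$.

\emph{Step 1: the multiplicity.} Write $F=\sum_\gamma F_\gamma(Y)(X-X(x))^\gamma$ and take $\gamma$ with $F_\gamma\ne0$. Then $r$
is at most $|\gamma|$ plus the multiplicity of $F_\gamma$ at $x$. By (Z1), $v_0|\gamma|\le\eta N/3$. Apply Lemma~\ref{lem:torus}
to $F_\gamma$ with $B=N/\omega$ and $\delta=12nv_0/(\eta\omega)$. This gives
\begin{equation}\label{eq:r}
v_0\,r\le2\eta N/3 .
\end{equation}
If $s=0$, any monomial of $f$ will do. So let $s\ge1$.

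\emph{Step 2: invariance.} All derivatives of $F$ of order $r-1$ vanish on $Z$. Differentiating them along $Z$ at
$x$ gives $\partial_{\mathbf e}f=0$. So $f$ is a polynomial in the linear forms that vanish at $\mathbf e$. These have a basis
\[
z'_j=z_j-c_ju_1\quad(1\le j\le k),\qquad u'_i=u_i-c'_iu_{i+1}\quad(1\le i<s),
\]
with all $c'_i\ne0$. Write $f=\tilde f(z',u')$.

\emph{Step 3: highest terms.} Give $z$ and $u_1$ the degree $0$, and give $u_i$ the degree $w_i$ for $i\ge2$. By
\eqref{eq:chart}, $f$ has degree at most $N$ in this grading. The highest terms of $z'_j$ and $u'_i$ are $z'_j$ and
$-c'_iu_{i+1}$, and these are algebraically independent. So no cancellation occurs in the top degree, and every
monomial $z'^\tau u'^\beta$ of $\tilde f$ satisfies $\sum_{i<s}w_{i+1}\beta_i\le N$. By (Z1) and \eqref{eq:r} it satisfies
\[
v_0|\tau|+\sum_{i<s}v_i\beta_i\le v_0r+\frac\eta3N\le\eta N .
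\]

\emph{Step 4: lowest terms.} By (Z1), $v_0<v_1<\dots<v_s$. So the terms of least $v$-weight of $z'_j$ and $u'_i$ are
$z_j$ and $u_i$. Hence a monomial of least weight of $\tilde f$ occurs in $f$ with the same exponents. By Step~3 its
$v$-weight is at most $\eta N$.
\end{proof}

\subsection{Degree and contact}
Let $Z\subset\G$ be a closed irreducible curve, and let $p$ run over the points of its smooth complete model. Let
$\|\ord_p\|^*$ be the dual norm of the linear form $\nu\mapsto\ord_pY^\nu$. With $\ord_p0=+\infty$, put
\[
\deg Z=\sum_p\max\Big(\frac{\|\ord_p\|^*}{\omega},\ \max_{i\in I}\frac{-\ord_pX_i}{w_i}\Big).
\]
If $p$ lies over one of the points $x_J$, use the local coordinates centered there and define the \emph{contact}
\[
h_p=\min\Big(\min_j\frac{\ord_pz_j}{v_0},\ \min_{i\in I}\frac{\ord_pu_i}{v_i}\Big).
\]
For all other $p$ put $h_p=0$.

\begin{proposition}\label{prop:curve}
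Under the hypotheses of Theorem~\ref{thm:zero}, every closed irreducible curve $Z\subset\G$ satisfies
$(1-2\eta)\sum_ph_p\le\deg Z$.
\end{proposition}
\begin{proof}
A polynomial of degree at most $N_1$ has at most $N_1\deg Z$ poles on the model of $Z$. So it suffices to find
$N_1>0$ and a polynomial $F_1$ of degree at most $N_1$, not identically zero on $Z$, with
\begin{equation}\label{eq:goal}
\ord_pF_1\ge(1-2\eta)N_1h_p\qquad\text{for all $p$ over the points $x_J$}.
\end{equation}
Condition \eqref{eq:goal} holds if $F_1$ has $v$-order at least $(1-2\eta)N_1$ at the points $x_J$ that lie on $Z$.
Let $I'$ be the set of $i\in I$ for which $du_i$ vanishes identically on $Z$.

\emph{Step 1: the general case.} If $I'=\emptyset$, take for $F_1$ the derivative of $F$ given by Lemma~\ref{lem:along},
and $N_1=N$. From now on let $I'\ne\emptyset$.

\emph{Step 2: residues.} Let $\Gamma'$ be the set of $\nu$ for which $Y^\nu$ is constant on $Z$. It is the common
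kernel of the maps $\nu\mapsto\ord_pY^\nu$, so it is a primitive sublattice. Extend these maps linearly to
$\Gamma\otimes\C$. The residue of $du_i$ at $p$ is then the value of the corresponding map at $\ell_i$. Hence
$I'\subseteq I(\Gamma')$. For $i\in I(\Gamma')$ we have $du_i=dX_i$ on $Z$, so $X_i$ is constant on $Z$ for $i\in I'$. By (Z3), $Z$
contains at most one of the points $x_J$. We may assume that it contains one, which we call $x$.

If some $i\in I(\Gamma')$ is not in $I'$, take $F_1=X_i-X_i(x)$ and $N_1=w_i$. On $Z$ near $x$ we have $F_1=u_i$, so
$\ord_pF_1\ge v_ih_p\ge w_ih_p$. We may thus assume that $I'=I(\Gamma')$. Then $\Gamma'\ne\Gamma$, since $Z$ is not a point.

\emph{Step 3: restriction.} Put $\bar\Gamma=\Gamma/\Gamma'$ and $\bar I=I\setminus I'$. The curve lies in the subvariety on
which $Y^\nu$ $(\nu\in\Gamma')$ and $X_i$ $(i\in I')$ take their values at $x$. After a translation in the torus, this
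subvariety is the space $\bar\G$ attached to $\bar\Gamma$, to $\bar I$ and to the images of the $\ell_i$.

The degree of $Z$ is the same in $\bar\G$ as in $\G$, because the dual of the quotient norm is the restriction of the dual
norm. The contacts are also the same, because the omitted local coordinates vanish on $Z$. So we may look for $F_1$
on $\bar\G$. There no $du_i$ vanishes identically on $Z$, and no nontrivial character is constant on $Z$.

\emph{Step 4: a short character.} If some nonzero $\nu\in\bar\Gamma$ has $\omega\|\nu\|\le v_0$, take $F_1=Y^\nu-Y^\nu(x)$
and $N_1=v_0$.

\emph{Step 5: no short character.} Otherwise (Z2) holds on $\bar\G$ with $\omega_1=12n\omega/\eta$ in place of $\omega$.
Compare the two counts \eqref{eq:count} on $\bar\G$, for the weight $\omega_1$. By (Z4), for large $N_1$ there is a
nonzero polynomial on $\bar\G$ of degree at most $N_1$ for $\omega_1$ and of $v$-order at least $N_1$ at $x$. By
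Lemma~\ref{lem:along} it has a derivative $F_1$ that is not identically zero on $Z$ and has $v$-order at least
$(1-\eta)N_1$ at $x$. Since $\omega\le\omega_1$, the degree of $F_1$ for $\omega$ is also at most $N_1$.
\end{proof}

\section{From the curve inequality to the zero estimate}\label{sec:nef}

We use three standard facts.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item A lattice polytope $\Pi$ of dimension $g$ defines a projective toric variety $\mathcal X$ with an ample line bundle
$\mathcal A$. The monomials in $\Pi$ generate $\mathcal A$, and $\mathcal A^g=g!\vol\Pi$ \cite[\S3.4, \S5.3]{Fu1}.
\item Let $\varphi:\mathcal X'\to\mathcal X$ be the blow-up of an ideal $\mathfrak a$ of finite colength, and write
$\mathfrak a\mathcal O_{\mathcal X'}=\mathcal O(-E)$. Then $(\varphi^*\mathcal A-E)^g=\mathcal A^g-\sum_xe(\mathfrak a_x)$, where
$e$ is the Samuel multiplicity \cite[\S4.3]{Fu2}.
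\item A divisor of nonnegative degree on every curve of a projective variety has nonnegative top
self-intersection (Kleiman; \cite[Theorem~1.4.9]{La}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
We first make the data rational. Choose a norm $\|\cdot\|'\le\omega\|\cdot\|$ whose unit ball is a rational polytope.
Choose positive rationals $w'_i\le w_i$ for $i\in I$, and rationals $v'_i\ge v_i/(1-2\eta)$ for $i\in I\cup\{0\}$.
Let $\deg'$ and $h'_p$ be the degree and the contacts for these data, with torus weight $1$.
Proposition~\ref{prop:curve} gives $\sum_ph'_p\le\deg'Z$ for every curve $Z\subset\G$.

Take a positive integer $N_0$ such that all $N_0/v'_i$ are integers and
\[
\Pi=\{(\nu,\gamma)\in(\Gamma\otimes\R)\times\R_{\ge0}^I:\ \|\nu\|'+w'\cdot\gamma\le N_0\}
\]
is a lattice polytope. The affine chart of $\mathcal X$ attached to the face $\gamma=0$ is $\G$. The monomials at the
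vertices of $\Pi$ show that $\mathcal A$ has degree $N_0\deg'Z$ on the closure of a curve $Z\subset\G$.

In the completed local ring at $x_J$, consider the ideal generated by the $z_j^{N_0/v'_0}$ and the $u_i^{N_0/v'_i}$. It has
finite colength, so it is extended from the local ring. Its multiplicity is $N_0^g/(v_0'^{\,k}\prod_{i\in I}v'_i)$. These $K$
ideals define an ideal sheaf $\mathfrak a$ on $\mathcal X$, which we blow up.

The divisor $\varphi^*\mathcal A-E$ has nonnegative degree on every curve of $\mathcal X'$. Indeed, on a contracted curve
$-E$ has positive degree. A curve whose image misses $\G$ does not meet $E$. Any other curve is the strict
transform of the closure of a curve $Z\subset\G$, and the degree on it is $N_0(\deg'Z-\sum_ph'_p)\ge0$. By (i)--(iii),
\[
\frac{K\,N_0^g}{v_0'^{\,k}\prod_{i\in I}v'_i}\le g!\vol\Pi .
\]
Divide by $N_0^g$, and let the rational data tend to $\omega\|\cdot\|$, $w_i$ and $v_i/(1-2\eta)$. The first volume in
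\eqref{eq:count} then gives \eqref{eq:zero}.
\end{proof}

\section{The auxiliary polynomial and the arithmetic lower bound}\label{sec:ar}

\subsection{The setting of Sections \ref{sec:ar}--\ref{sec:par}}
Keep the hypotheses of Theorem~\ref{thm:prod}. For each $i$ let $(b_{i0},\dots,b_{in})$ be a vector showing that $Q_i$ is
$\kappa_i$-exceptional. Let $\Lambda_i$ be the value of its form, and put $\ell_i=(b_{i1},\dots,b_{in})$. Then
\[
|\Lambda_i|\le r_i:=Q_i^{1-d(\kappa_i+1)}\le Q_i^{1-2d},
\]
so $\ell_i\ne0$ by \eqref{eq:liou}. The three weights of the $i$-th form are
\[
w_i=\log Q_i,\qquad\mu_i=\frac{\kappa_i+1}{n+1}\,w_i,\qquad v_i=\frac{\kappa_i}n\,w_i .
\]
They satisfy
\begin{equation}\label{eq:three}
P^4\le w_i\le\mu_i\le v_i\le\Big(1+\frac1n\Big)\mu_i,\qquad\Phi(\kappa_i)=\frac{\mu_i^{n+1}}{w_iv_i^n}.
\end{equation}
We also put
\[
\eta=\frac\sigma{4n},\qquad\mu_0=\frac1{d(n+1)},\qquad v_0=P^3,\qquad L=\sum_{i=1}^m\Big(1+\log\frac{v_i}{w_i}\Big).
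\]
The \emph{$\mu$-weight} and the \emph{$\mu$-order} are defined like the $v$-weight and the $v$-order. We shall often use
that $n^2D/\sigma$ and $m+\log\Omega$ are at most $P/1000$; in particular $1/\mu_0\le P$.

Give $\Z^n$ the norm $\|\nu\|=\sum_js_j|\nu_j|$. For a nonzero primitive sublattice $\Gamma\subseteq\Z^n$ put
\[
I(\Gamma)=\{1\le i\le m:\ell_i\in\Gamma\otimes\C\},\qquad\Psi(\Gamma)=\rho(\Gamma)\prod_{i\in I(\Gamma)}\frac{\mu_i}{w_i}.
\]
In this section and the next we fix such a lattice $\Gamma$, of rank $k$, an integer $K\ge1$ and a number $\omega$, and we assume
\begin{equation}\label{eq:margins}
L\le\frac{P^2}{100},\qquad\log(4n\Omega K)\le P^2,\qquad\omega\ge KP^2,\qquad
\Big(\frac{P^5\omega}{\mu_0}\Big)^k=\Psi(\Gamma).
\end{equation}
Section~\ref{sec:par} shows how to arrange this. Let $\G$ be the space of Section~\ref{sec:zero} for $\Gamma$ and
$I=I(\Gamma)$. For $0\le J<K$ let $x_J\in\G$ be the point
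\[
Y^\nu=\alpha^{J\nu}\quad(\nu\in\Gamma),\qquad X_i=Jb_{i0}\quad(i\in I).
\]

To a polynomial $F$ on $\G$ we attach the entire function
\[
\widehat F(z,u)=F\big(e^z,u-\ell(z)\big),\qquad z\in\C^n,\ u\in\C^I .
\]
The point $x_J$ corresponds to $z=J\lambda$ and $u_i=J\Lambda_i$. The function $\widehat F$ depends on $z$ only through its
image in $\Hom(\Gamma,\C)$. Fix $k$ of the $n$ variables whose coordinate subspace maps isomorphically onto
$\Hom(\Gamma,\C)$. The weighted orders of $\widehat F$ are the same whether we expand in these $k$ variables or in all $n$.

\subsection{Denominators}
Let $y$ be one of the two systems of weights $\mu$ and $v$. For $i\in I$ put
\[
\Log_i(t)=\sum_{1\le q\le y_i/y_0}(-1)^{q-1}\frac{t^q}q .
\]
In $\widehat F(J\lambda+z,J\Lambda+u)$ replace $z_j$ by $\log(1+t_j)$ and $u_i$ by
$u_i+\sum_jb_{ij}\big(\log(1+t_j)-\Log_i(t_j)\big)$. The result is
\begin{equation}\label{eq:trunc}
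F\Big(\big(\alpha_j^J(1+t_j)\big)_j,\ \big(Jb_{i0}+u_i-\textstyle\sum_jb_{ij}\Log_i(t_j)\big)_i\Big).
\end{equation}
If $t_j$ has the weight $y_0$, this substitution changes each variable by terms of strictly larger $y$-weight. So
it preserves the $y$-order and the coefficients of least $y$-weight.

\begin{lemma}\label{lem:den}
Let $N>0$. There is a positive integer $\Delta$ with $\log\Delta\le2LN/y_0$ and with the following property. Let
$Y^\nu X^\gamma$ have degree at most $N$, let $0\le J<K$ and let $y_0|\tau|\le N$. Write the coefficient of
$t^\tau u^\beta$ in \eqref{eq:trunc} for $F=Y^\nu X^\gamma$ as $\alpha^{J\nu}c$. Then $\Delta c\in\mathcal O_\K$, and every
conjugate of $c$ has absolute value at most
\[
2^{|\tau|+\|\nu\|}\exp\big(N-w\cdot\beta+N/P\big).
\]
\end{lemma}
\begin{proof}
Cauchy's inequality on $|t_j|=\frac12$, $|u_i|=Q_i$ bounds each conjugate by
\[
2^{|\tau|+\|\nu\|}(K+n)^{|\gamma|}e^{w\cdot(\gamma-\beta)}.
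\]
Here $w\cdot\gamma\le N$ and $|\gamma|\le N/P^4$, and $\log(K+n)\le P^2$ by \eqref{eq:margins}.

For the denominator, multiply out the product. Each term of $c$ is an algebraic integer divided by a product of
integers $q$, one for each chosen factor $t_j^q/q$. The sum of these integers is at most $N/y_0$. At most $N/w_i$ of
them come from the index $i$, and those are at most $y_i/y_0$. So we can take
\[
\Delta=\prod_{i\in I}\ \prod_{p^s\le y_i/y_0}p^{\lfloor\min(N/w_i,\ N/(y_0p^s))\rfloor},
\]
where $p^s$ runs over the prime powers. Put $x_1=w_i/y_0$ and $x_2=y_i/y_0$. Chebyshev's bound
$\psi(x)=\sum_{p^s\le x}\log p\le2x$ gives
\[
\sum_{p^s\le x_2}\min\Big(\frac1{x_1},\frac1{p^s}\Big)\log p=\frac{\psi(x_2)}{x_2}+\int_{x_1}^{x_2}\frac{\psi(x)}{x^2}\,dx
\le2+2\log\frac{y_i}{w_i}.
\]
Since $y_i\le v_i$, summing over $i$ gives $\log\Delta\le2LN/y_0$.
\end{proof}

\subsection{The polynomial}
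Let $|F|$ denote the sum of the absolute values of the coefficients of $F$.

\begin{proposition}\label{prop:aux}
For all large $N$ there is a nonzero polynomial $F$ on $\G$ with coefficients in $\Z$, of degree at most $N$, with
$|F|\le e^{N/P}$ and with $\mu$-order at least $N$ at $x_0$.
\end{proposition}
\begin{proof}
Take $y=\mu$ and $J=0$ in \eqref{eq:trunc}. We require the coefficients of $\mu$-weight less than $N$ to vanish, in $u$
and in the $k$ chosen variables $t_j$. These are $U'$ linear equations over $\K$ in $U$ unknowns. By \eqref{eq:count} and
\eqref{eq:margins},
\[
U'/U\longrightarrow(\omega/\mu_0)^k/\Psi(\Gamma)=P^{-5k}\qquad(N\to\infty).
\]
By Lemma~\ref{lem:den}, after multiplication by $\Delta$ the coefficients of the equations are algebraic integers with
conjugates at most $\exp\big((2LP+P+3)N\big)\le\exp(P^3N)$. In an integral basis we obtain $DU'$ equations over $\Z$
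with coefficients at most $B=c_\K\exp(P^3N)$, where $c_\K$ depends on the basis only.

Siegel's lemma gives a nonzero integer solution bounded by $(UB)^{DU'/(U-DU')}$. For large $N$ this exponent is at most
$2DP^{-5}\le P^{-4}/500$. Since $U$ grows polynomially in $N$, we get $|F|\le e^{N/P}$ for large $N$.
\end{proof}

Fix such $N$ and $F$.

\begin{proposition}\label{prop:lower}
Let $0\le J<K$, and suppose that $F$ has $v$-order at most $N$ at $x_J$. Let $\xi\ne0$ be the coefficient of a monomial
$z^\tau u^\beta$ of least $v$-weight in $\widehat F(J\lambda+z,J\Lambda+u)$. Then
\[
\log|\xi|\ \ge\ -(d-1)(N-w\cdot\beta)-(5d-3)N/P .
\]
\end{proposition}
\begin{proof}
The number $\xi$ is also the coefficient of $t^\tau u^\beta$ in \eqref{eq:trunc} for $y=v$. In particular $\xi\in\K$. For a
place $\wp$ of $\K$ let $|\cdot|_\wp$ extend the usual absolute value of $\Q$ at the place below, and let $\delta_\wp$ be the
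local degree divided by $D$. The archimedean $\delta_\wp$ have sum $1$, and $\delta_\wp=1/d$ at the place of the
inclusion $\K\subset\C$.

The exponents of $F$ satisfy $|\nu_j|\le N/(\omega s_j)$. Hence $\log|\alpha^{J\nu}|_\wp\le m_\wp$, where
\[
m_\wp=\frac{KN}\omega\sum_j\frac{\big|\log|\alpha_j|_\wp\big|}{s_j}\ge0,\qquad
\sum_\wp\delta_\wp m_\wp=\frac{KN}\omega\sum_j\frac{2\mathrm h(\alpha_j)}{s_j}\le\frac{2nKN}\omega\le\frac NP .
\]
Now apply Lemma~\ref{lem:den}. At a finite place, $\log|\xi|_\wp\le m_\wp-\log|\Delta|_\wp$, and
$\log\Delta\le2LN/v_0\le N/P$. Since $|\tau|+\|\nu\|\le N/v_0+N/\omega\le N/P$, at an archimedean place
\[
\log|\xi|_\wp\le m_\wp+N-w\cdot\beta+3N/P .
\]
We use these bounds at all places except that of the inclusion. The product formula gives
\[
0\le\frac1d\log|\xi|+\Big(1-\frac1d\Big)\Big(N-w\cdot\beta+\frac{3N}P\Big)+\frac{2N}P. \qedhere
\]
\end{proof}

\section{The analytic upper bound}\label{sec:an}

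\begin{lemma}\label{lem:schwarz}
On the polydisc $|z_j|\le Ks_j$, $|u_i|\le Kr_i$ we have
\[
\log|\widehat F(z,u)|\le-dnN-(d-1)N+3N/P .
\]
\end{lemma}
\begin{proof}
Let $\Sigma$ be the sum of the absolute values of the terms of the Taylor series of $\widehat F$ at the origin, evaluated at
$z_j=eKs_j$, $u_i=KQ_i$. Since $|b_{ij}|\le Q_i$ and $1+e\sum_js_j\le4n\Omega$,
\[
\Sigma\le|F|\max_{\nu,\gamma}\ e^{eK\|\nu\|}\prod_{i\in I}(4n\Omega KQ_i)^{\gamma_i}\le e^{N+3N/P}.
\]
The maximum is over the monomials of $F$, and the last step uses \eqref{eq:margins}.

We have $r_i=Q_ie^{-d(n+1)\mu_i}$ and $d(n+1)\mu_0=1$. So on the polydisc of the lemma, the term in $z^\tau u^\beta$ is at most
$\exp\big(-d(n+1)(\mu_0|\tau|+\mu\cdot\beta)\big)$ times its contribution to $\Sigma$. Only terms of $\mu$-weight at least
$N$ occur. Hence $|\widehat F|\le e^{-d(n+1)N}\Sigma$.
\end{proof}

\begin{proposition}\label{prop:vanish}
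The polynomial $F$ has $v$-order at least $(1-\eta)N$ at every $x_J$, $0\le J<K$.
\end{proposition}
\begin{proof}
Suppose that this fails at $x_J$, and take $\xi$, $\tau$, $\beta$ as in Proposition~\ref{prop:lower}. Then
$v\cdot\beta<(1-\eta)N$. The polydisc with center $(J\lambda,J\Lambda)$ and radii $1$ in $z_j$ and $r_i$ in $u_i$ lies in
the polydisc of Lemma~\ref{lem:schwarz}. Since $-\log r_i=dnv_i+(d-1)w_i$, Cauchy's inequality gives
\[
\log|\xi|\le-dn(N-v\cdot\beta)-(d-1)(N-w\cdot\beta)+3N/P .
\]
Together with Proposition~\ref{prop:lower} this yields $n(N-v\cdot\beta)\le5N/P$, so $n\eta<5/P$. But
$n\eta=\sigma/4\ge250/P$.
\end{proof}

\section{Parameters and the end of the proof}\label{sec:par}

Suppose that Theorem~\ref{thm:prod} fails. Its hypotheses remain true when the $\kappa_i$ are lowered towards $n$, and
$\Phi$ is continuous with $\Phi(n)=1$. So we may assume that
\begin{equation}\label{eq:equal}
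\prod_{i=1}^m\Phi(\kappa_i)=e^{\sigma m}P^{20n^2}\Omega .
\end{equation}

\subsection{The number of points}
Put
\[
\Theta=e^{\sigma m/n}\prod_{i=1}^m\frac{v_i}{\mu_i},\qquad K=\lceil3P^{9n}\Theta\rceil\le4P^{9n}\Theta .
\]
By \eqref{eq:three} we have $1\le\Theta\le e^{2m}$ and
\[
\log\frac{v_i}{w_i}=\log\Phi(\kappa_i)+(n+1)\log\frac{v_i}{\mu_i}\le\log\Phi(\kappa_i)+2 .
\]
Since $\log P\le P/100$, it follows from \eqref{eq:equal} that
\begin{gather*}
L\le4m+\log\Omega+20n^2\log P\le P^2/100,\\
\log(4n\Omega K)\le\log(16n)+\log\Omega+9n\log P+2m\le P^2 .
\end{gather*}
These are the first two conditions in \eqref{eq:margins}. In particular $K<Q_1$.

\subsection{The lattice}\label{sec:lattice}
Among the nonzero primitive sublattices of $\Z^n$ choose $\Gamma$, of rank $k$, for which
\[
S=\Psi(\Gamma)^{1/k}
\]
is largest. The maximum exists. Indeed, nonzero vectors have norm at least $1$, so by Minkowski's second theorem a
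positive lower bound for $\rho(\Gamma)$ bounds all successive minima of $\Gamma$ and leaves finitely many lattices.

We have $\rho(\Z^n)=2^n/\Omega$. By \eqref{eq:three} and \eqref{eq:equal},
\[
S^n\ge\Psi(\Z^n)=\frac{2^n}\Omega\prod_{i=1}^m\Phi(\kappa_i)\Big(\frac{v_i}{\mu_i}\Big)^n=\big(2P^{20n}\Theta\big)^n .
\]
Hence $S\ge KP^8$. Put $\omega=\mu_0S/P^5$. Then $\omega\ge KP^2$, and all of \eqref{eq:margins} holds.

The set $I=I(\Gamma)$ is not empty. Otherwise Minkowski's first theorem would give $S^k=\rho(\Gamma)\le k!\,2^k$, so $S\le2n$.

\subsection{The hypotheses of the zero estimate}
\emph{Conditions \textup{(Z1)} and \textup{(Z2)}.} We have $12n/\eta\le P$ and $v_0=P^3$, while $w_i\ge P^4$,
$\omega\ge P^4$ and $\|\nu\|\ge1$ for $\nu\ne0$. The inequality $v_i\le\eta w_{i+1}/3$ is the second condition in
\eqref{eq:sep}.

\emph{Condition \textup{(Z3)}.} Let $i\in I(\Gamma')$, and suppose that $X_i$ and all $Y^\nu$, $\nu\in\Gamma'$, agree at
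$x_J$ and $x_{J'}$ with $J\ne J'$. Then $b_{i0}=0$, and $(J-J')\,\nu\cdot\lambda\in2\pi\sqrt{-1}\,\Z$ for all $\nu\in\Gamma'$.
The $\lambda_j$ are linearly independent over $\Q$ and $\ell_i\ne0$, so $\Gamma'$ has rank $1$. Let $\nu$ be its generator, a
primitive vector of $\Z^n$. Then $\ell_i=x\nu$ with a nonzero $x\in\mathcal O_\K$ whose conjugates are at most $Q_i$.
By \eqref{eq:liou},
\[
|\Lambda_i|=|x|\,|\nu\cdot\lambda|\ge Q_i^{1-d}\,\frac{2\pi}K>Q_i^{-d}\ge r_i,
\]
a contradiction. The case $\Gamma'=\Gamma$ shows that the points $x_J$ are distinct.

\emph{Condition \textup{(Z4)}.} Let $\Gamma'\subsetneq\Gamma$ be primitive with $I(\Gamma')\ne\emptyset$. Then $\Gamma'\ne0$. Put
$\bar k=k-\rk\Gamma'$. By the Brunn--Minkowski inequality, the largest section of the unit ball parallel to
$\Gamma'\otimes\R$ is the central one. So Fubini's theorem gives
\[
\rho(\Gamma/\Gamma')\ge\binom k{\bar k}^{-1}\frac{\rho(\Gamma)}{\rho(\Gamma')}\ge n^{-\bar k}\,\frac{\rho(\Gamma)}{\rho(\Gamma')}.
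\]
By the choice of $\Gamma$ we have $\Psi(\Gamma)/\Psi(\Gamma')\ge S^{\bar k}$. Since $v_i\ge\mu_i$, the left side of (Z4) is at least
\[
\Big(\frac{\eta v_0S}{12n^2\omega}\Big)^{\bar k}=\Big(\frac{\eta P^8}{12n^2\mu_0}\Big)^{\bar k}>1 .
\]

\subsection{Proof of Theorem \ref{thm:prod}}
By Propositions~\ref{prop:aux} and~\ref{prop:vanish}, Theorem~\ref{thm:zero} applies. Insert
$\rho(\Gamma)=S^k\prod_{i\in I}w_i/\mu_i$ in \eqref{eq:zero}. This gives
\[
K\le(1-2\eta)^{-k-|I|}\Big(\frac{v_0S}\omega\Big)^k\prod_{i\in I}\frac{v_i}{\mu_i}.
\]
Here $(1-2\eta)^{-1}\le e^{4\eta}=e^{\sigma/n}$ and $v_0S/\omega=P^8/\mu_0\le P^9$. Also $k\le n$, $|I|\le m$, and
$v_i/\mu_i\ge1$ for every $i\le m$. Hence $K\le eP^{9n}\Theta$, which contradicts the choice of $K$. \qed

\section{Remarks}

\subsection{What is taken from earlier work}\label{sec:used}
The space $\G$, the coordinates \eqref{eq:chart}, the points $x_J$ and the weighted simplices are those of
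\cite{OAI,L,C}. So are the truncated logarithms, the residue argument, and the plan of proving an inequality for curves
and then passing to a blow-up.

Positivity on a blow-up as a route to Dyson's lemma goes back to Esnault and Viehweg \cite{EV}. Lemma~\ref{lem:along} is
in the spirit of Dyson's lemma and of Nakamaye's proof of it \cite{Na}, where derivatives in one variable are paid for by
the degrees in the later ones. Adapting the construction to an extremal subgroup is an idea of Philippon and
Waldschmidt \cite{PW}.

The deductions in Section~\ref{sec:red} follow the usual pattern for algebraic numbers \cite{DR,BP,Ev,AB}. Examples with
about $\log\log$ of the height many good approximations were given for algebraic numbers by Mueller and Schmidt \cite{MS}.

\subsection{One form and two forms}
For $m=\sigma=1$, Theorem~\ref{thm:prod} gives $\kappa\le e^3nP^{20n^2}\Omega$ whenever $Q$ is $\kappa$-exceptional and
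$\log Q\ge P^4$. This is a bound of Baker's type. For fixed $n$ and $D$ it is weaker than the best ones \cite{BW,Wa}
by a power of $\log\Omega$.

For $m=2$, one known small form improves the effective bound for all forms of sufficiently larger height, as in the
Thue--Siegel principle \cite{Bo}. For example, let $a$ be a convergent of $e$ with a large numerator $A$, and take
$n=\sigma=1$ and $\Omega=\log A$. Then $|\log a-1|\le1/A$, so $\exp(P^4)$ is $(P^{-4}\log A)$-exceptional. As
$\Phi(\kappa)\ge\kappa/4$ for $n=1$, the number $\log a$ has an effective irrationality exponent
$\ll(\log\log A)^{24}$. The same example shows that for $n=1$ the factor $\Omega$ in Theorem~\ref{thm:prod} cannot be
replaced by a smaller power of $\Omega$.

\subsection{What is not proved}
We bound the number of exceptional intervals but not their position. So the constant in the theorem of \cite{C} remains
ineffective. The exceptions constructed in Section~\ref{sec:red} all have height less than $A$, and we do not know whether
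those of larger height lie in a number of subspaces that is independent of $A$. We do not claim that the dependence
on $n$ and $\eps$ is optimal.

For forms with $b_0=0$ we obtain the exponent $n$, as in \cite{C}. The exponent $n-1$ predicted by Lang and Waldschmidt
\cite[Chapter~1]{Wa} is not reached. For $d>1$ our exponent is the optimal one for coefficients in $\mathcal O_\K$, but it
does not improve the exponent of \cite{CC} for rational coefficients.

\end{document}
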